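# A short proof of the submodular width dichotomy for constraint satisfaction and conjunctive queries

Claude

*Autonomous unpublished manuscript*

**Abstract**

For a class $\mathcal H$ of hypergraphs, let CSP($\mathcal H$) be the constraint satisfaction problem on instances whose hypergraph lies in $\mathcal H$. Marx proved that, for recursively enumerable $\mathcal H$ and under the Exponential Time Hypothesis (ETH), this problem is fixed-parameter tractable exactly when $\mathcal H$ has bounded submodular width. The hardness half of his proof passes through a long sequence of results on separators and flows. Lanzinger's recent version of the theorem under FPT $\neq$ W[1] rests on the same results.

We give a short, self-contained proof of both versions. The algorithm has a single branching rule. For hardness, we round fractional separators with two dyadic grids, and read the required routing off an optimal solution of one linear program. The argument also loses less than the original. For submodular width $w$, the exponent in the ETH lower bound improves from $w^{1/4}$ to $w/\log w$, and so does the lower bound on adaptive width.

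## 1 Introduction

Which hypergraphs make conjunctive queries easy to evaluate? For fixed-parameter tractability, Marx [16] answered this question completely. The purpose of this paper is to give a much shorter proof of his answer.

**Conjunctive queries and constraint satisfaction.** A Boolean conjunctive query asks whether the join of some database tables is nonempty. Equivalently, it asks whether a constraint satisfaction problem (CSP) has a solution, where each constraint is given by listing its allowed tuples. The scopes of the constraints form a hypergraph on the variables, and CSP($\mathcal H$) denotes the problem restricted to hypergraphs from $\mathcal H$. Since queries are typically far smaller than databases, the hypergraph is taken as the parameter.

**The dichotomy.** For bounded arities, Grohe [9] showed that tractability is governed by treewidth. For unbounded arities, Marx introduced submodular width (see Section 3) and proved the following.

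**Theorem 1.1** ([16]). *Assume ETH. For a recursively enumerable class $\mathcal H$ of hypergraphs, CSP($\mathcal H$) is fixed-parameter tractable if and only if $\mathcal H$ has bounded submodular width.*

**Earlier proofs.** The algorithmic half has several proofs. Marx's algorithm alternates between enforcing consistency and splitting the instance into uniform parts, as do the algorithm of Berkholz and Schweikardt [6] and Guanaco [2]. PANDA [4] follows a proof of an information inequality. Jaguar [1] uses a set function to guide its joins and splits.

For the hardness half, we know of only one route. Marx rounds fractional separators and obtains a highly connected set. He then bounds the weight of multicuts, transfers the connectivity to a union of cliques, and finds a concurrent flow between the cliques. Finally, he applies an embedding theorem for line graphs of complete graphs from [14]. Lanzinger [12] strengthened the conclusion to W[1]-hardness by changing the last step, starting from Marx's highly connected cliques.

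**Our results.** We prove the following without using any lemma of these papers.

**Theorem 1.2** (Main). *Let $\mathcal H$ be a recursively enumerable class of hypergraphs.*

1. *If $\mathcal H$ has bounded submodular width, then CSP($\mathcal H$) is fixed-parameter tractable.*
2. *Otherwise, CSP($\mathcal H$) is W[1]-hard. Moreover, unless ETH fails, it cannot be solved in time $f(H)\cdot\|I\|^{o(\mathrm{subw}(H)/\log \mathrm{subw}(H))}$ for any function $f$.*

This contains Theorem 1.1 and Lanzinger's version of it. The corresponding exponent in [16, Theorem 7.1] is $o(\mathrm{subw}(H)^{1/4})$. The proof saves work in three places.

- **Flows.** The main saving is a linear program that packs *fans*, which are families of paths with a common root. Deleting paths from a fan preserves feasibility, while optimality forces any two fans in use to share many endpoints. These two facts yield $k$ edges that can be joined to a random common center with constant congestion. This replaces all of [16, Sections 6.1 and 6.2], as well as the embedding theorem of [14].
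- **Separators.** Rounding a fractional separator is easy when the intervals representing adjacent vertices are nested. Two shifted grids reduce the general case to this one. This replaces the analysis of classes, offsets and directed paths in [16, Theorem 5.7].
- **The algorithm.** We branch whenever the table sizes violate submodularity by a fixed margin. Neither consistency nor uniformity is maintained. This part streamlines known algorithms, and we do not aim for the sharper exponents of [1, 2, 4].

**What is borrowed.** From Marx [16] we take the overall plan and several devices, all proved again here. These are the concave correction term in Section 4, the cost of an ordered set and the distance intervals in Section 5, the greedy choice of edges meeting half a unit of flow in Section 6, and the simulation along connected sets in Section 7.

The heavy/light step is that of Abo Khamis, Ngo and Suciu [3], and letting submodularity guide it follows Jaguar [1]. The two grids are the "one-third trick" of harmonic analysis (see, e.g., [17]). Region growing is due to Leighton and Rao [13], and the dual of our linear program is a spreading relaxation in the sense of [8]. Both were adapted to hypergraphs by Korchemna et al. [11]. Routing through a random intermediate vertex goes back to Valiant and Brebner [20]. The idea of obtaining W[1]-hardness by splitting vertex names into digits is due to Lanzinger [12].

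**Why W[1]-hardness?** Two recent manuscripts claim to refute ETH [5, 18]. If they are correct, the lower bound in Theorem 1.1 is informative only in its W[1] form. We make no use of these claims. Our reduction is unconditional and gives both forms.

**Organization.** Sections 2 and 3 contain definitions. Section 4 gives the algorithm, and Sections 5–7 prove hardness. Each of these four sections begins with the one theorem that is needed from it.

## 2 Preliminaries

**Constraint satisfaction problems.** Let $V$ be a set of variables and $D$ a domain. A *table on* $X\subseteq V$ is a set of assignments $X\to D$, called its *rows*. Its *scope* is $X$ and its *arity* is $|X|$. An assignment *satisfies* the table if its restriction to $X$ is a row.

An instance $I$ is a collection of explicitly listed tables, called *constraints*. A *solution* is an assignment $V\to D$ satisfying all of them. We write $\|I\|$ for the length of the input. The hypergraph $H=(V,E)$ of $I$ has the scopes as its edges. *Fixed-parameter tractable* means solvable in time $f(H)\|I\|^{O(1)}$ with $f$ computable.

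**Hypergraphs.** Hypergraphs are finite and nonempty, and every vertex lies in an edge. Two distinct vertices are *adjacent*, or *neighbors*, if some edge contains both. Paths, connected sets and components refer to this adjacency. We identify a path with its vertex set, which may be a single vertex. We write $N(C)$ for the set of vertices outside $C$ with a neighbor in $C$. The hypergraph $H[X]$ has vertex set $X$, and its edges are the nonempty sets $e\cap X$ for $e\in E$.

**Weights and distances.** A *weighting* is a function $y:E\to\mathbb R_{\ge0}$. For $X\subseteq V$, put
$$y[X]=\sum_{e:\ e\cap X\ne\emptyset}y(e),$$
and abbreviate $y[\{v\}]$ to $y[v]$. The *distance* $d(z,v)$ is the minimum of $y[P]$ over all $z$–$v$ paths $P$, or $\infty$ if there is none. A *ball of radius* $\rho$ is a set of the form $\{v: d(z,v)\le\rho\}$. A connected set $X$ lies in the ball of radius $y[X]$ around any of its vertices. Also,
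$$d(z,v)-y[v]\le d(z,u)\qquad\text{whenever $u$ and $v$ lie in a common edge.}\tag{1}$$

**External results.** Besides linear programming duality, we use two standard facts.

- Deciding whether a graph has a clique of size $h$, with parameter $h$, is W[1]-hard [7].
- If 3SAT with $m$ clauses can be solved in time $2^{o(m)}$, then 3SAT with $n$ variables can be solved in time $2^{o(n)}$, that is, ETH fails [10].

Logarithms are binary unless a base is shown.

## 3 Width parameters

A *tree decomposition* of $H$ is a tree whose nodes carry subsets of $V$, called *bags*. Every edge must be contained in a bag, and the nodes whose bags contain a given vertex must form a subtree. For $b:2^V\to\mathbb R$, the *$b$-width* of the decomposition is the largest value of $b$ on a bag.

Call $b$ *admissible* if it is monotone, $b(\emptyset)=0$, $b(e)\le1$ for every edge $e$, and $b$ is *submodular*:
$$b(X)+b(Y)\ge b(X\cap Y)+b(X\cup Y)\qquad\text{for all }X,Y\subseteq V.$$

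**Definition 3.1** ([15, 16]). The *submodular width* $\mathrm{subw}(H)$ is the least $w$ such that, for every admissible $b$, some tree decomposition of $H$ has $b$-width at most $w$. The *adaptive width* $\mathrm{adw}(H)$ is defined in the same way, using only admissible functions of the form $b(X)=\sum_{v\in X}b(\{v\})$.

Write $b(v\mid X)=b(X\cup\{v\})-b(X)$. Every admissible $b$ satisfies
$$0\le b(v\mid Y)\le b(v\mid X)\le1\qquad\text{for }X\subseteq Y.\tag{2}$$

## 4 From table sizes to submodular functions

This section proves the first part of Theorem 1.2.

**Theorem 4.1.** *Let $w\ge1$ be an integer. An instance $I$ with $n$ variables whose hypergraph has submodular width at most $w$ can be solved in time $2^{w2^{O(n)}}\|I\|^{O(w)}$.*

The idea is to keep, for every set of variables, an upper bound on the number of assignments that need to be considered. If the logarithms of these bounds are far from submodular, then we can branch so that one bound drops substantially in each branch. Otherwise, the definition of submodular width supplies a good decomposition.

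*Proof.* Let $q\ge2$ be the least integer with $q^{n^2}\ge\|I\|$, and put $M=q^{2wn^2}$. Since $q\le2(q-1)$, we have $M\le(2^{n^2}\|I\|)^{2w}$.

Each node of the search tree holds a collection of tables. The root holds the constraints of $I$ and the one-row table on $\emptyset$. A node holding an empty table rejects.

At any other node, let $r(X)$ be the minimum of $M$ and the numbers of rows of all tables whose scope contains $X$. Then $r$ is monotone, $r(\emptyset)=1$, and $r(e)\le q^{n^2}$ for every edge $e$. If $r(X)<M$, we project a table attaining the minimum onto $X$. This gives a table $R_X$ with at most $r(X)$ rows.

**Branching.** Suppose that some $X,Y\subseteq V$ satisfy
$$q^2\,r(X)\,r(Y)<r(X\cap Y)\,r(X\cup Y).\tag{3}$$
By monotonicity, $r(X),r(Y)<M$. Call an assignment to $X\cap Y$ *heavy* if it extends to at least $\Delta=q\,r(Y)/r(X\cap Y)$ rows of $R_Y$. Create two children, each with one additional table.

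- The first gets the table of heavy assignments to $X\cap Y$. It has at most $r(Y)/\Delta=r(X\cap Y)/q$ rows.
- The second gets the table of assignments to $X\cup Y$ that satisfy $R_X$ and $R_Y$ and are not heavy on $X\cap Y$. It has at most $r(X)\Delta<r(X\cup Y)/q$ rows.

An assignment satisfying all tables of the parent satisfies all tables of one of the children. In a child that does not reject immediately, $\sum_{Z\subseteq V}\log_q r(Z)$ has dropped by at least $1$. This sum lies between $0$ and $2^n\cdot2wn^2$, so the search tree has $2^{w2^{O(n)}}$ nodes.

**Leaves.** Suppose that no pair satisfies (3). Put
$$h(X)=n^2-|V\setminus X|^2,\qquad b(X)=\frac{\log_q r(X)+h(X)}{2n^2}.$$
Then $b$ is monotone, $b(\emptyset)=0$, and $b(e)\le1$ for every edge $e$. The submodular inequality is trivial if $X\subseteq Y$ or $Y\subseteq X$. For other pairs, $\log_q r$ violates it by at most $2$, while
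$$h(X)+h(Y)-h(X\cap Y)-h(X\cup Y)=2\,|X\setminus Y|\,|Y\setminus X|\ge2.$$
Thus $b$ is admissible, and some tree decomposition has $b$-width at most $w$. As $h$ is positive on nonempty sets, every bag $B$ has $r(B)<M$. We may assume that there are at most $n$ bags, so a decomposition with this property can be found among $2^{O(n^2)}$ candidates.

Now run the usual dynamic program [21]. From each bag table $R_B$, remove the rows violating a constraint of $I$ with scope inside $B$. Then, working upwards in the decomposition, remove each row that agrees with no remaining row of some child bag. Accept if a row of the root bag survives. This happens exactly when some solution of $I$ satisfies all the tables $R_B$.

Every solution of $I$ satisfies all tables of some leaf of the search tree. Hence some leaf accepts if and only if $I$ has a solution. The work at each node is polynomial in $M$, which gives the stated running time. □

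## 5 From submodular functions to highly connected distributions

Call a probability distribution $\mu$ on $V$ *$K$-connected* if, for every weighting of total weight at most $K$, some ball $A$ of radius $1$ has $\mu(A)>3/4$.

**Theorem 5.1.** *There is a constant $c$ such that, for every $K\ge2$, every hypergraph with submodular width greater than $cK\log K$ has a $K$-connected distribution.*

We show that a weighting of small total weight can be rounded to a cheap separator whose components lie in balls of radius $1$. If no distribution is $K$-connected, this gives balanced separators, and these give a tree decomposition. Throughout the section, $H$ and an admissible function $b$ are fixed.

### 5.1 The cost of a list

A *list* is a set of vertices with a linear order. The *price* of a vertex $v$ in a list $S$ is
$$p_S(v)=b(v\mid\text{the neighbors of $v$ that precede it in }S).$$
For $X\subseteq V$, write $p_S(X)=\sum_{v\in S\cap X}p_S(v)$, and let $\mathrm{cost}(S)=p_S(S)$. This is the quantity $b_\pi(S)$ of [16].

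A subset of a list inherits its order. The *concatenation* $S\circ T$ is the list $S$ followed by $T\setminus S$. By (2), a vertex does not become more expensive in a new list if all its earlier neighbors from the old list still precede it.

**Proposition 5.2.** *Let $S$ and $T$ be lists and let $y$ be a weighting.*

*(a) $b(S)\le\mathrm{cost}(S)$.*

*(b) $\sum_{v\in S}y[v]\,p_S(v)\le y[S]$.*

*(c) $\mathrm{cost}(S\circ T)\le\mathrm{cost}(S)+\mathrm{cost}(T)$.*

*(d) If $Z$ is a component of $V\setminus S$, then $\mathrm{cost}(S\circ(T\cap Z))\le\mathrm{cost}(S)+p_T(Z)$.*

*Proof.* The values $b(v\mid\text{all predecessors of }v)$ sum to $b(S)$, and by (2) each is at most $p_S(v)$. This proves (a).

Let $e$ be an edge and $v\in S\cap e$. The predecessors of $v$ in $S\cap e$ are neighbors of $v$, so $p_S(v)\le b(v\mid\text{its predecessors in }S\cap e)$. Summing gives $p_S(e)\le b(S\cap e)\le1$. The left side of (b) equals $\sum_e y(e)p_S(e)$, and only edges meeting $S$ contribute. This proves (b).

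In (c) and (d), the vertices of $S$ keep their prices. Every other vertex of the concatenation is still preceded by all its earlier neighbors from $T$. For (d), this holds because $N(Z)\subseteq S$. □

### 5.2 Rounding with two grids

The first lemma makes a single cut around a vertex $z$.

**Lemma 5.3.** *Let $y$ be a weighting, $z$ a vertex, and $U$ a set of vertices $v$ with $0<y[v]\le1$ and $d(z,v)<\infty$. For $v\in U$, let $I_v$ be the closed interval from $d(z,v)-y[v]$ to $d(z,v)$. Then for every real $r$ there are $t\in[r,r+1]$ and a list $S\subseteq U$ such that $S$ contains every $v\in U$ with $t\in I_v$, and $\mathrm{cost}(S)\le12\,y[U]$.*

*Proof.* For $v\in U$, let $\ell_v\in\{4,2,1,\frac12,\dots\}$ be the power of two with $3y[v]<\ell_v\le6y[v]$. Consider the two grids $\ell_v\mathbb Z$ and $\frac43+\ell_v\mathbb Z$. The integer $4/\ell_v$ is not divisible by $3$, so points of different grids are at least $\ell_v/3$ apart. The interval $I_v$ is shorter than this, so it misses one of the grids.

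Put $v$ into $U_1$ if $I_v$ misses the first grid, and into $U_2$ otherwise. Let $J_v\supseteq I_v$ be the open interval between two consecutive points of the corresponding grid. Order each of $U_1$ and $U_2$ by nonincreasing $\ell_v$, and let $p(v)$ be the price of $v$ in its own list.

Suppose that $u$ is an earlier neighbor of $v$ in the same list. By (1), $I_u$ and $I_v$ intersect. Since the grid of $v$ refines the grid of $u$, it follows that $J_v\subseteq J_u$.

Let $S_t$ be the sublist of $U_1\circ U_2$ formed by the vertices $v$ with $t\in J_v$. By the previous paragraph, every vertex of $S_t$ keeps all its earlier neighbors from its own list. Its price in $S_t$ is therefore at most $p(v)$. Applying Proposition 5.2(b) to $U_1$ and to $U_2$, we get
$$\int_r^{r+1}\mathrm{cost}(S_t)\,dt\le\sum_{v\in U}\ell_v\,p(v)\le6\sum_{v\in U}y[v]\,p(v)\le12\,y[U].$$
Hence some $S_t$ with $t\in[r,r+1]$ is as required. □

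We now cut repeatedly, charging each cut to the weight of the region that it removes.

**Lemma 5.4.** *Let $K\ge2$ and let $y_0$ be a weighting of total weight at most $K$. There is a list $S$ of cost $O(K\log K)$ such that every component of $V\setminus S$ lies in a ball of radius $1$ with respect to $y_0$. The implied constant is absolute.*

*Proof.* Put $\rho=20\log K$ and $y(e)=\rho\,y_0(e)+1/|E|$. The total weight $Y$ of $y$ is at most $\rho K+1$, which implies $2\log Y+3\le\rho$. From now on distances refer to $y$. It suffices to place every component in a ball of radius $\rho$.

Call $v$ *light* if $y[v]\le1$. By Proposition 5.2(b), the other vertices, in any order, form a list of cost at most $Y$. We concatenate this list with the one that the following claim gives for the set of all light vertices. The total cost is at most $25Y=O(K\log K)$.

*Claim.* Every set $U$ of light vertices contains a list $S$ of cost at most $24\,y[U]$ such that every component of $U\setminus S$ lies in a ball of radius $\rho$.

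We use induction on $|U|$. If every component $C$ of $U$ has $y[C]<1$, the empty list works. Otherwise, take a vertex $z$ in a component $C$ with $y[C]\ge1$, and write $B_r=\{v\in U:d(z,v)\le r\}$.

Grow a connected subset $X$ of $C$ from $z$, one vertex at a time, until $y[X]\ge1$. Then $y[X]\le2$, so $X\subseteq B_2$ and $y[B_2]\ge1$. Since $y[B_r]$ never exceeds $Y$, there is an even $r$ with $2\le r\le2\log Y+2$ and
$$y[B_{r+2}]\le2\,y[B_r].$$
Apply Lemma 5.3 to $B_{r+2}$ and $r$. We obtain $t\in[r,r+1]$, so that $t\le\rho$, and a list $S_1$ of cost at most $24\,y[B_r]$.

Let $U'=\{v\in U:d(z,v)-y[v]>t\}$. A vertex $v$ of $U$ outside $B_t\cup U'$ has $t\in I_v$. Being light, it lies in $B_{r+2}$, and hence in $S_1$. Thus $U\setminus S_1\subseteq B_t\cup U'$. By (1), no edge meets both $B_t$ and $U'$, so $y[B_r]+y[U']\le y[U]$.

As $z\notin U'$, induction gives a list $S_2$ for $U'$. Then $S=S_1\circ S_2$ has cost at most $24\,y[U]$. Every component of $U\setminus S$ lies either in $B_t$ or in a component of $U'\setminus S_2$. This proves the claim and the lemma. □

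### 5.3 Building the decomposition

What remains is the usual recursion from balanced separators to tree decompositions [19]. The measure to be balanced is given by the prices on the current boundary.

*Proof (of Theorem 5.1).* Suppose that no distribution is $K$-connected. Let $\sigma=O(K\log K)$ be one more than the cost bound of Lemma 5.4. We prove the following by induction on $|C|$.

> If $C$ is a nonempty connected set and $W\supseteq N(C)$ is a list of cost at most $4\sigma$, then $H[C\cup N(C)]$ has a tree decomposition of $b$-width at most $5\sigma$ in which some bag contains $N(C)$.

If $\mathrm{cost}(W)>0$, the distribution $p_W/\mathrm{cost}(W)$ is not $K$-connected. Apply Lemma 5.4 to a weighting that witnesses this. We obtain a list $S$ with
$$p_W(Z)\le\tfrac34\,\mathrm{cost}(W)\le3\sigma\qquad\text{for every component $Z$ of }V\setminus S.$$
If $\mathrm{cost}(W)=0$, the empty list has this property. In either case, append a vertex of $C$ to $S$ if it does not already contain one. The property persists, and $\mathrm{cost}(S)\le\sigma$.

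Let $C'$ be a component of $C\setminus S$, and let $Z$ be the component of $V\setminus S$ containing it. By Proposition 5.2(d), the list $W'=S\circ(W\cap Z)$ has cost at most $4\sigma$. A vertex of $N(C')\setminus S$ lies in $Z$ but not in $C$, so it lies in $N(C)\subseteq W$. Hence $N(C')\subseteq W'$, and the induction hypothesis applies to $C'$ and $W'$.

Create a new bag $B=N(C)\cup(S\cap C)$. It contains every $N(C')$, and $b(B)\le b(W)+b(S)\le5\sigma$ by Proposition 5.2(a). For each $C'$, attach $B$ to a bag containing $N(C')$ in the decomposition obtained for $C'$. An edge of $H[C\cup N(C)]$ either lies in $B$, or meets some $C'$ and then lies in $C'\cup N(C')$. The result is therefore the required tree decomposition.

Apply the statement to each component of $V$, with $W$ empty, and join the resulting trees. Since $b$ was an arbitrary admissible function, $\mathrm{subw}(H)\le5\sigma$. □

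## 6 From highly connected distributions to routers

Let $e_1,\dots,e_k$ be edges, called *hubs*. A *spider* consists of a vertex, its *center*, and $k$ paths, its *legs*, where the $i$-th leg joins the center to a vertex of $e_i$. The legs may overlap.

A *$k$-router* consists of $k$ hubs and a sequence of $s\ge1$ spiders for these hubs, such that every edge of $H$ meets at most $9s$ of the $ks$ legs. Spiders may repeat, and legs are counted with multiplicity.

**Theorem 6.1.** *If $H$ has an $18k$-connected distribution, then it has a $k$-router.*

### 6.1 Packing fans

Let $\mu$ be an $18k$-connected distribution. A *fan* $F$ consists of a root vertex, a possibly empty set $A_F\subseteq V$, and a path $F_v$ from the root to each $v\in A_F$. We call the pair $(F,v)$ a *ray*, and say that it meets an edge if $F_v$ does.

Introduce a variable $\lambda_F\ge0$ for each of the finitely many fans, and give the ray $(F,v)$ the *mass* $\lambda_F\mu(v)$. Consider the linear program
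$$\begin{aligned}&\text{maximize}&&\sum_F\lambda_F\left(\mu(A_F)-\tfrac23\right)\\&\text{subject to}&&\sum_{(F,v)\text{ meets }e}\lambda_F\,\mu(v)\le1\qquad\text{for every }e\in E.\end{aligned}$$
The objective is the total mass minus a charge of $2/3$ per unit of fan weight. The program is feasible, and it is bounded because every ray meets an edge.

Fix an optimal solution $\lambda$, with value $\phi$. By optimality,
$$\mu(A_F)\ge\tfrac23\qquad\text{whenever }\lambda_F>0.\tag{4}$$

**Lemma 6.2.** *We have $\phi>2k$.*

*Proof.* By duality, there is a weighting $y$ of total weight $\phi$ such that
$$\sum_{v\in A_F}\mu(v)\,y[F_v]\ge\mu(A_F)-\tfrac23\qquad\text{for every fan }F.$$
Let $A$ be a ball of radius $1/9$. The shortest paths from its center to its vertices form a fan, so $\mu(A)/9\ge\mu(A)-2/3$, that is, $\mu(A)\le3/4$. Thus every ball of radius $1$ for the weighting $9y$ has measure at most $3/4$. As $\mu$ is $18k$-connected, $9\phi>18k$. □

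Optimality also supplies the hubs.

**Lemma 6.3.** *There are edges $e_1,\dots,e_k$ and pairwise disjoint sets of rays $G_1,\dots,G_k$, each of mass at least $1/2$, such that every ray of $G_i$ meets $e_i$.*

*Proof.* Suppose that $e_1,\dots,e_{i-1}$ have been chosen, where $i\le k$. From every fan, delete the rays meeting one of these edges. Keep the weights of the fans, adding them up if fans become identical. The deleted mass is less than $k$, so the resulting solution has value greater than $\phi-k>\phi/2$.

Twice this solution would have value greater than $\phi$, so it is infeasible. Hence the remaining rays that meet some edge $e_i$ have mass greater than $1/2$. Let $G_i$ consist of these rays, regarded as rays of the original fans. □

*Proof (of Theorem 6.1).* Take the hubs from Lemma 6.3, and let $\Lambda=\sum_F\lambda_F$. Each coefficient of the objective is at most $1/3$, so $\Lambda\ge3\phi>6k$.

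We construct a random spider. Choose a fan $F^0$ with probability $\lambda_{F^0}/\Lambda$, and use its root as the center. Then, for each $i=1,\dots,k$:

1. Independently choose a ray $(F^i,v_i)\in G_i$, with probability proportional to its mass.
2. Choose a vertex $u_i$ from $\mu$ conditioned on $A_{F^0}\cap A_{F^i}$.

By (4), this intersection has measure at least $1/3$. So, whichever fans were chosen, $u_i=v$ has conditional probability at most $3\mu(v)$. The set
$$F^0_{u_i}\cup F^i_{u_i}\cup F^i_{v_i}$$
is connected, contains the center, and meets $e_i$. Choose the $i$-th leg inside it.

Fix a ray $(F,v)$, of mass $m=\lambda_F\mu(v)$. We bound the expected number of indices $i$ for which it is used in each of the three positions.

- As $(F^0,u_i)$, the expectation is at most $k\cdot(\lambda_F/\Lambda)\cdot3\mu(v)\le m/2$.
- As $(F^i,u_i)$, it is at most $2\lambda_F\cdot3\mu(v)=6m$. Indeed, $\Pr[F^i=F]$ is at most twice the mass of the rays of $F$ in $G_i$. The sets $G_i$ are disjoint, so these probabilities sum to at most $2\lambda_F$.
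- As $(F^i,v_i)$, it is at most $2m$, because the ray belongs to at most one $G_i$.

The rays meeting a given edge have total mass at most $1$. Therefore each edge meets at most $8.5$ legs in expectation. There are finitely many spiders, so we can approximate their distribution by a rational one while keeping all these expectations below $9$. Clearing denominators gives a $k$-router. □

Together, Theorems 5.1 and 6.1 show that
$$\text{every hypergraph of large enough submodular width $w$ has a $k$-router with }k=\Omega(w/\log w).\tag{5}$$

### 6.2 A consequence for adaptive width

This subsection is not needed for Theorem 1.2. Clearly $\mathrm{adw}(H)\le\mathrm{subw}(H)$, and Marx [16] proved that $\mathrm{adw}(H)=\Omega(\mathrm{subw}(H)^{1/4})$. Routers give a nearly linear bound. For hypergraphs of bounded incidence degeneracy or bounded independence number, such a bound already follows from [12].

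**Corollary 6.4.** *If $\mathrm{subw}(H)=w\ge2$, then $\mathrm{adw}(H)=\Omega(w/\log w)$.*

*Proof.* Adaptive width is always at least $1$. By (5), it suffices to show that a $k$-router forces $\mathrm{adw}(H)\ge k/36$. Shortcut the legs to induced paths, so that each has at most two vertices in any edge. Then
$$b(X)=\frac1{18s}\sum_{\text{legs }Q}|Q\cap X|$$
is admissible and additive.

In a tree decomposition, assign each hub to a node whose bag contains it. Choose a node $x$ whose removal leaves only subtrees with at most $k/2$ hubs each, and let $B$ be its bag. In any spider, the legs avoiding $B$ have a connected union, so their hubs are all assigned to one of these subtrees. Hence at least $k/2$ legs of each spider meet $B$, and $b(B)\ge k/36$. □

## 7 From routers to hardness of CSP

This section proves the second part of Theorem 1.2.

**Theorem 7.1.** *If $\mathcal H$ is recursively enumerable and has unbounded submodular width, then CSP($\mathcal H$) is W[1]-hard. If, in addition, CSP($\mathcal H$) can be solved in time $f(H)\|I\|^{g(\mathrm{subw}(H))}$ with $g(w)=o(w/\log w)$, then ETH fails.*

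A $k$-router can simulate any $k$ constraints on Boolean variables. Each constraint is checked at its own hub, and each variable is carried to the hubs that need it by one spider.

**Lemma 7.2.** *Suppose that we are given $H$, a $k$-router in $H$, and an instance $I_0$ with domain $\{0,1\}$ and $k$ constraints of arity at most $L$. Then an instance $I$ with hypergraph $H$, solvable if and only if $I_0$ is, can be constructed in time $C\cdot2^{O(L)}$. Here $C$ is computable from $H$ and the router, and the constant in the exponent is absolute.*

*Proof.* The *type* of a variable $x$ of $I_0$ is the set $T\subseteq\{1,\dots,k\}$ of indices of the constraints containing it. Discard variables of empty type. For each $T$, distribute the $n_T$ variables of type $T$ as evenly as possible among the $s$ spiders. For a variable $x$ of type $T$, let $\psi(x)$ be the union of the legs of its spider with indices in $T$. This set is connected and meets $e_i$ for every $i\in T$.

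The $i$-th leg of any one spider is used by at most
$$\sum_{T\ni i}(n_T/s+1)\le L/s+2^k$$
variables. An edge $e$ meets at most $9s$ legs, so the set $U_e=\{x:\psi(x)\cap e\ne\emptyset\}$ has size at most $9L+9s2^k$.

In $I$, the value of a vertex $v$ is a Boolean assignment to $U_v=\{x:v\in\psi(x)\}$. To build the constraint on an edge $e$, enumerate the Boolean assignments to $U_e$ that satisfy the $i$-th constraint of $I_0$ whenever $e=e_i$. Each of them contributes one row, made of its restrictions to the sets $U_v$ for $v\in e$. The bound on $|U_e|$ gives the running time.

A solution of $I_0$ gives a solution of $I$ by restriction. Conversely, take a solution of $I$. Adjacent vertices of $\psi(x)$ give $x$ the same value, because they lie in a common edge. By connectivity, all vertices of $\psi(x)$ agree on $x$. The resulting assignment satisfies the $i$-th constraint of $I_0$ by the definition of the constraint on $e_i$. □

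*Proof (of Theorem 7.1).* A router is a finite object whose defining property can be checked. We can therefore effectively enumerate all pairs consisting of a hypergraph in $\mathcal H$ and a router in it. By Theorems 5.1 and 6.1, a $k$-router appears in this enumeration for every $k$.

**Reduction from Clique.** Let $G$ be a graph with $n\ge2$ vertices, and let $h\ge2$. Name the vertices of $G$ by bit strings of length $\lceil\log n\rceil$. The instance $I_0$ has $h$ blocks of $\lceil\log n\rceil$ Boolean variables. For each pair of blocks, one constraint requires that they name two adjacent vertices. Thus $I_0$ has $k=\binom h2$ constraints of arity $2\lceil\log n\rceil$, and it is solvable exactly when $G$ has a clique of size $h$.

Run the enumeration until a $k$-router appears. This search, and the hypergraph it finds, depend only on $h$. Lemma 7.2 now produces an equivalent instance of CSP($\mathcal H$). The total time is $C(h)\,n^{O(1)}$ with $C$ computable, so this is a parameterized reduction.

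**Reduction from 3SAT.** Fix $H\in\mathcal H$, of submodular width $w$, and a $k$-router in $H$. Given a formula with $m$ clauses, split the clauses into $k$ groups of size at most $\lceil m/k\rceil$. Turn each group into one constraint, of arity at most $3\lceil m/k\rceil$, by listing its satisfying assignments. Apply Lemma 7.2 and then the assumed algorithm. This decides the formula in time
$$C'\cdot m^{O(1)}\cdot2^{O((1+g(w))\,m/k)},$$
where $C'$ does not depend on the formula and the other constants are absolute. By (5), the ratio $(1+g(w))/k$ can be made arbitrarily small. So for every $\delta>0$, some pair in the enumeration gives an $O(2^{\delta m})$ time algorithm.

To obtain a single algorithm, run the enumeration for $m$ steps. Then run brute force and the algorithms of all pairs found in parallel, until one of them answers. Every fixed pair is found once $m$ is large enough, so the running time is $2^{o(m)}$. Hence ETH fails. □

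Theorems 4.1 and 7.1 prove Theorem 1.2. A constant exponent is $o(w/\log w)$, so they also prove Theorem 1.1.

## 8 Conclusions

The hardness half of the dichotomy comes down to one combinatorial statement: submodular width greater than a constant times $k\log k$ forces a $k$-router. The router has constant congestion, so the same simulation lemma serves for both Clique and 3SAT. By the proof of Corollary 6.4, a $k$-router in turn forces submodular width $\Omega(k)$. Routers therefore determine submodular width up to a logarithmic factor.

Region growing in Lemma 5.4 is the only step that loses more than a constant factor. We leave open whether another argument can avoid this loss in Corollary 6.4 and show that $\mathrm{subw}(H)=O(\mathrm{adw}(H))$.
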